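# The complex Cremona group of rank three is not generated by involutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every field $k$ of characteristic zero, we show that $\operatorname{Bir}(\mathbb P^3_k)$ has a free group of rank $|k|$ as a free factor. In particular, $\operatorname{Bir}(\mathbb P^3_{\mathbb C})$ is not generated by elements of finite order. This settles the remaining case of a question of Dolgachev. We use the geography of log models to construct a tree on which the group acts. Its edges come from Cremona transformations of degree 31 attached to curves on Cayley's quartic symmetroid.

## 1. Introduction

Dolgachev asked whether $\operatorname{Bir}(\mathbb P^n_{\mathbb C})$ is generated by involutions (see [Dés]). The best previous results are the following.

* For $n=2$ the answer is yes, by the Noether–Castelnuovo theorem. Lamy and Schneider [LaS] extended this to all perfect fields.
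* Lin and Shinder [LiS] showed that the answer is no for $n\ge4$. They also treated $n=3$ over number fields and certain function fields. They proved, however, that their motivic invariant vanishes identically on $\operatorname{Bir}(\mathbb P^3_{\mathbb C})$.
* Blanc, Schneider and Yasinsky [BSY] showed that for $n\geq4$ the group surjects onto a free group of rank $|\mathbb C|$. They use fibrations in non-trivial Severi–Brauer surfaces, which do not exist on complex threefolds. They record $n=3$ as the remaining case of the question.
* For $n=3$, Blanc, Lamy and Zimmermann [BLZ] and Blanc and Yasinsky [BY] constructed large quotients. Zikas [Zik] proved that a free product of uncountably many copies of $\mathbb Z/2$ is a free factor. All these quotients are generated by involutions.

**Theorem A.** *Let $k$ be a field of characteristic zero. Then*
$$\operatorname{Bir}(\mathbb P^3_k)=G*\mathbb F,$$
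*where $G$ is a subgroup containing $\operatorname{PGL}_4(k)$, and $\mathbb F$ is a free group with a basis of $|k|$ transformations of degree $31$.*

**Corollary B.**

1. *$\operatorname{Bir}(\mathbb P^3_k)$ is not generated by $\operatorname{PGL}_4(k)$ together with all elements of finite order.*
2. *Every group of cardinality at most $|k|$ is a quotient of $\operatorname{Bir}(\mathbb P^3_k)$.*
3. *$\operatorname{Bir}(\mathbb P^n_{\mathbb C})$ is generated by involutions if and only if $n\le2$.*

Parts 1 and 2 follow by projecting onto $\mathbb F$. Part 3 combines part 1 with the results above.

**Method.** In the geography of Shokurov and Choi [SC], a polytope of boundaries has only finitely many weak log canonical models. Sarkisov links correspond to ridges of the *separatrix*, the frontier of the pseudo-effective region. This picture underlies the study of relations between links in [Kal] and [BLZ].

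We consider ridges whose central model satisfies a Noether–Fano condition. They define pairwise disjoint walls in the cone of all polarizations on all models of $\mathbb P^3$. Geography makes these walls locally finite, so they are dual to a tree (§2).

The idea that links occurring in no relation give free products is due to Lamy and Zimmermann [LZ] and to Zikas [Zik]. Their central models are double covers, so their links are involutions. We construct central models with no non-trivial automorphism (§§3–6). They are rational, non-Gorenstein complete intersections of type $(6,6)$ in $\mathbb P(1,2,2,2,3,3)$.

**Conventions.** In §§2–6 the ground field is algebraically closed of characteristic zero. By the Lefschetz principle we may argue over $\mathbb C$. "General" means in a dense Zariski open set. We use the cone, contraction, base point free and Kawamata–Viehweg vanishing theorems as in [KM]. A linear system is *mobile* if it has no fixed component. A *birational contraction* is a birational map whose inverse contracts no divisor.

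## 2. A tree from the geography of log models

A *model* is a normal projective variety with a birational map to $\mathbb P^3$. Two models are identified if the induced map between them is an isomorphism.

Let $\mathcal N$ be the direct limit, under pull-back, of the spaces $\operatorname{Pic}(W)_{\mathbb Q}$ over all smooth models $W$. Let $\mathcal C\subset\mathcal N$ be the cone of big and semiample classes. It is convex over $\mathbb Q$, and $\operatorname{Bir}(\mathbb P^3)$ acts on it. For any model $Z$, push-forward gives a linear map $\mathcal N\to\operatorname{Cl}(Z)_{\mathbb Q}$, written $M\mapsto M_Z$.

**Definition 2.1.** A model $Z$ is a *wall model* if the following hold.

* **(W1)** $Z$ is terminal, $-K_Z$ is ample, and $\dim\operatorname{Cl}(Z)_{\mathbb Q}=2$.
* **(W2)** For every mobile system $\mathcal M\subset|-nK_Z|$ defining a generically finite map, the pair $(Z,\frac1n\mathcal M)$ is terminal.

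Its *wall* is $\mathcal W(Z)=\{M\in\mathcal C: M_Z\in\mathbb QK_Z\}$. This is the zero set in $\mathcal C$ of a linear form $\lambda_Z\colon\mathcal N\to\operatorname{Cl}(Z)_{\mathbb Q}/\mathbb QK_Z\cong\mathbb Q$.

**Lemma 2.2.** *Let $Z$ be a wall model and $M\in\mathcal W(Z)$. Define $\tau>0$ by $K_Z+\tau M_Z\sim_{\mathbb Q}0$.*

(a) *On any smooth model $W$ carrying $M$, the number $\tau$ is the least $t$ for which $K_W+tM$ is pseudo-effective.*

(b) *$M$ lies on the wall of no other wall model.*

(c) *Suppose $M$ is pulled back from a $\mathbb Q$-factorial terminal model $Y$. Then $Y\dashrightarrow Z$ is a birational contraction. It is a weak log canonical model of every klt pair $(Y,\Delta)$ with $\Delta\sim_{\mathbb Q}\tau M$.*

*Proof.* The threshold in (a) is unchanged on passing to a higher smooth model. So we may assume that $\nu\colon W\to Z$ is a morphism. Apply (W2) to the push-forward of a free multiple of $M$. This gives
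$$K_W+\tau M\sim_{\mathbb Q}N,$$
where $N$ is effective and its support is the union of all $\nu$-exceptional divisors. Being exceptional, $N$ is the only effective divisor in its class. Moreover
$$(K_W+tM)\cdot(\nu^*K_Z)^2=(t/\tau-1)(-K_Z)^3,$$
which is negative for $t<\tau$. This proves (a).

Suppose that also $M\in\mathcal W(Z')$, and take $W$ dominating both models. By (a), $Z$ and $Z'$ give the same $\tau$, hence the same $N$. So $Z\dashrightarrow Z'$ is an isomorphism in codimension one. Both varieties are Fano, so it is an isomorphism. This proves (b).

For (c), let $\mu\colon W\to Y$ be a morphism and write $K_W=\mu^*K_Y+N'$. The divisor $N'$ is effective and contains every $\mu$-exceptional divisor. By uniqueness, $N=\mu^*\mu_*N+N'$. Hence every $\mu$-exceptional divisor is $\nu$-exceptional. Finally, $K_Z+\Delta_Z\sim_{\mathbb Q}0$ is nef, and
$$\mu^*(K_Y+\Delta)-\nu^*(K_Z+\Delta_Z)=\mu^*\mu_*N\geq0.\qquad\square$$

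We use the finiteness of geography [SC] in the unconditional form proved in [BCHM, Theorem E]:

> Let $Y$ be smooth and projective, and let $A_0$ be a general ample $\mathbb Q$-divisor. Let $B_1,\dots,B_r$ be effective $\mathbb Q$-divisors with each $(Y,A_0+B_j)$ klt. As $B$ runs through the convex hull of the $B_j$, the pairs $(Y,A_0+B)$ have only finitely many weak log canonical models in total.

**Lemma 2.3.** *A segment $[M_0,M_1]\subset\mathcal C$ meets only finitely many walls.*

*Proof.* Choose a smooth model $Y$ carrying $M_0$ and $M_1$. Choose rational numbers $0<a<b$ such that $K_Y+a(M_0+M_1)$ is not pseudo-effective and both $K_Y+bM_i$ are big. If a point $M$ of the segment lies on a wall, then its threshold $\tau$ lies in $[a,b]$, by Lemma 2.2(a).

The four classes $aM_i,bM_i$ are nef and big. So they have klt representatives $A_0+B_j$ with a common general ample part $A_0$. The class $\tau M$ lies in their convex hull. Now apply Lemma 2.2(c) and the finiteness theorem. $\square$

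**Proposition 2.4.** *Let $\mathbb G\subset\operatorname{Bir}(\mathbb P^3)$ be a subgroup. Suppose that elements $\chi_i\in\mathbb G$, $i\in I$, are given by diagrams of birational morphisms*
$$\mathbb P^3\longleftarrow X_i\longrightarrow Z_i\longleftarrow X_i^+\longrightarrow\mathbb P^3,$$
*where $X_i$ and $X_i^+$ are projective, $\mathbb Q$-factorial and small over $Z_i$. Suppose that the $Z_i$ are pairwise non-isomorphic wall models with trivial automorphism groups.*

*Then the $\chi_i$ freely generate a free group $\mathbb F$, and $\mathbb G=G*\mathbb F$ for a subgroup $G\supset\mathbb G\cap\operatorname{PGL}_4$.*

*Proof.* Consider the $\mathbb G$-translates of the walls $\mathcal W(Z_i)$. Two points of $\mathcal C$ lying on none of these walls belong to the same *chamber* if none of the walls separates them. Form a graph whose vertices are the chambers. Join two chambers by an edge if exactly one wall separates them.

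*The graph is a tree.* A segment joining two chambers crosses finitely many walls, at distinct points, by Lemmas 2.3 and 2.2(b). So the graph is connected. A wall is convex and disjoint from every other wall, so it lies on one side of each of them. It therefore corresponds to at most one edge. A closed path crosses each wall an even number of times, so there is no embedded cycle.

*The edges.* Let $H\in\mathcal C$ be the hyperplane class and put $H_i'=\chi_i^*H$. By Lemma 2.2(c), neither class lies on a wall, since $\operatorname{Cl}(\mathbb P^3)$ has rank one. Let $A_i\in\mathcal C$ be the pull-back of $-K_{Z_i}$.

The segments $[H,A_i]$ and $[A_i,H_i']$ are pulled back from $X_i$ and $X_i^+$. If $\mathcal W(Z)$ meets one of them, then Lemma 2.2(c) gives a birational contraction from $X_i$ or $X_i^+$ to $Z$. Both class groups have rank two, so this contraction is small. Hence $Z=Z_i$.

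The classes $H$ and $H_i'$ lie on opposite sides of $\mathcal W(Z_i)$. Indeed, on $X_i$ they are movable and define divisorial contractions of $X_i$ and $X_i^+$, so they lie on the boundary of the two-dimensional movable cone. The class $A_i$ lies in its interior. We need the two boundary rays to be distinct, that is, $\chi_i\notin\operatorname{PGL}_4$. **We include this among the hypotheses of the proposition.** In our application it is immediate, because $H+H_i'=8A_i$ on $X_i$.

Thus $\mathcal W(Z_i)$ gives an edge joining the chamber $v_0$ of $H$ to $\chi_i^{-1}v_0$. Every edge is a translate of one of these, so $\mathbb G$ is transitive on vertices.

*The action.* By Lemma 2.2(b), an element carrying $\mathcal W(Z_i)$ to $\mathcal W(Z_j)$ induces an isomorphism $Z_i\to Z_j$. Hence $\mathbb G$ acts freely on unoriented edges, and the orbits are indexed by $I$. The quotient graph is a bouquet of loops with trivial edge groups. The structure theorem for groups acting on trees [Ser, I.5.4] gives the assertion, with $G=\operatorname{Stab}(v_0)$. $\square$

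## 3. Curves on a quartic symmetroid

Let $\Lambda$ be a general symmetric $4\times4$ matrix of linear forms on $\mathbb P^3$, and let $\bar S=\{\det\Lambda=0\}$. We recall some classical facts (see [Cos]).

These surfaces depend on nine moduli. The singularities of $\bar S$ are ten nodes $p_0,\dots,p_9$, at which $\Lambda$ has rank two. Let $R$ be the minimal resolution, a K3 surface. Let $h$ be the plane class, let $e_i$ be the exceptional curves, and put $e=e_1+\dots+e_9$.

The kernel of $\Lambda$ defines a morphism $R\to\mathbb P^3$. Let $\eta$ be the pull-back of $\mathcal O(1)$ under it. The adjugate of $\Lambda$ has rank one on the smooth part of $\bar S$ and vanishes simply along each $e_i$. Hence $2\eta=3h-e_0-e$. Put
$$\Gamma=\eta+2h-e=\tfrac12(7h-e_0-3e).$$
Then
$$\Gamma^2=8,\qquad\Gamma\cdot h=14,\qquad\Gamma\cdot e_0=1,\qquad\Gamma\cdot e_i=3\quad(i\ge1).$$

**Lemma 3.1.** *For general $\Lambda$:*

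(a) *$\bar S$ contains no line. In particular no three nodes are collinear.*

(b) *$|\Gamma|$ is base point free, of dimension $5$.*

(c) *The identity is the only automorphism of $R$ fixing $h$.*

*Proof.* These conditions are constructible, so we may take $\Lambda$ very general. Then $\operatorname{Pic}R$ has rank $11$. Let $L=\langle h,e_0,\dots,e_9,\eta\rangle$. It consists of the classes
$$r=ah-\sum_{i=0}^9c_ie_i$$
whose coefficients are all in $\mathbb Z$ or all in $\frac12+\mathbb Z$.

We first check that $\operatorname{Pic}R=L$. Every integral class has $4a,2c_i\in\mathbb Z$. If $\operatorname{Pic}R\neq L$, there is therefore an integral class $r\notin L$ with $2r\in L$. Modulo $L$ it is half the sum of a non-empty set of the $e_i$. Such a set has $8$ or $16$ elements [Nik], hence $8$. Adding $\eta$ shows that some class $\frac12(h-e_i-e_j)$ is integral. It has square $0$ and degree $2$. By Riemann–Roch, $R$ would be covered by lines or conics, which is impossible.

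(a) All classes in $L$ have even degree.

(b) By [SD], a nef and big class on a K3 surface is free unless it has degree $1$ on an elliptic curve. As $\Gamma$ is effective, it suffices to consider curves $r$ with $a>0$ and $r^2\in\{-2,0\}$. By Cauchy–Schwarz,
$$\Gamma\cdot r=14a-c_0-3\sum_{i\ge1}c_i\ \ge\ 14a-\sqrt{82\,(2a^2-r^2/2)}.$$

If $r^2=0$, then $a\ge1$, because $a=\frac12$ would give $\sum c_i^2=\frac12<\frac{10}4$. So $\Gamma\cdot r\ge14-\sqrt{164}>1$.

If $r^2=-2$, the coefficients are integers, since the other classes in $L$ have square divisible by $4$. For $a\ge2$ the displayed bound is positive. For $a=1$ we have $\sum c_i^2=3$, so $\Gamma\cdot r\ge14-9>0$.

(c) The transcendental lattice has odd rank, so an automorphism acts on it by $\pm1$ [Huy, Ch. 3]. It acts on $L^*/L$ by the same sign. If it fixes $h$, it permutes the $e_i$.

The $45$ elements $\frac12(e_i+e_j)\in L^*/L$ are distinct and of order two, so each is fixed. Thus the automorphism is trivial on $L$. The element $\frac14h+\frac12e_0\in L^*/L$ has order four, so the sign is $+1$. The Torelli theorem finishes the proof. $\square$

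Let $S$ be obtained from $R$ by contracting $e_1,\dots,e_9$ to nodes $q_1,\dots,q_9$. In $\operatorname{Cl}(S)$ put $\alpha=\eta-h$. This class is non-Cartier at each $q_i$, and
$$e_0=h-2\alpha,\qquad\Gamma=3h+\alpha,\qquad h^2=4,\qquad h\cdot\alpha=2,\qquad\alpha^2=\tfrac12.$$

Projection from $p_0$ is a double cover $\kappa\colon S\to\mathbb P^2$ given by $|2\alpha|$. It is finite by Lemma 3.1(a), so $\alpha$ is ample. Its involution $\sigma$ satisfies $D+\sigma D=\kappa^*\kappa_*D$. Therefore
$$\sigma\alpha=\alpha,\qquad\sigma h=8\alpha-h,\qquad\delta:=\sigma(e_0)\sim6\alpha-h.$$
The curves $e_0$ and $\delta$ avoid the $q_i$.

Riemann–Roch on $S$ reads
$$\chi(S,j\alpha+mh)=2+\tfrac12(j\alpha+mh)^2-\begin{cases}9/4&j\text{ odd},\\0&j\text{ even}.\end{cases}\tag{3.1}$$
It follows that
$$H^i(S,\alpha)=H^i(S,-\alpha)=H^i(S,h-\alpha)=0\quad\text{for all }i.\tag{3.2}$$
Indeed, all three Euler characteristics vanish. For $\pm\alpha$, use vanishing and duality. Since $(h-\alpha)\cdot e_0=-1$, we have $h^0(h-\alpha)=h^0(h-\alpha-e_0)=h^0(\alpha)=0$. Also $h^2(h-\alpha)=h^0(\alpha-h)=0$.

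**Lemma 3.2.** *There are cubic forms $f,g$ in $y=(y_0,y_1,y_2)$ such that*
$$\bigoplus_{j\ge0}H^0(S,j\alpha)=\mathbb C[y,u,v]/(u^2-f,\ v^2-g),$$
*with $\deg y_i=2$ and $\deg u=\deg v=3$. The involution $\sigma$ is induced by $v\mapsto-v$.*

*Proof.* Choose coordinates $(t:y_0:y_1:y_2)$ with $p_0=(1:0:0:0)$. After a congruence, $t$ occurs only in the entries $(1,2)$ and $(2,1)$ of $\Lambda$, with coefficient $1$. The cofactors $f,g$ of the entries $(1,1)$ and $(2,2)$ then depend only on $y$. By Jacobi's identity, the discriminant of $\det\Lambda$ in $t$ is $4fg$. Since $\bar S$ is irreducible, $fg$ is not a square.

On $R$ the cubic $f$ cuts out $2D+e_0+e$ with $D\in|\eta|$. On $S$ this gives $\kappa^*\{f=0\}=2(D-e_0)$, and $D-e_0\sim3\alpha$. So $f=u^2$, and likewise $g=v^2$, with $u,v\in H^0(3\alpha)$.

Since $fg$ is not a square, $1,u,v,uv$ are independent over $\mathbb C[y]$. Their span has dimension $m^2+2$ in degree $2m>0$, and $m^2+m$ in degree $2m+1$. By (3.1) and vanishing, it is the whole ring. $\square$

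## 4. The wall models

Call $C\in|\Gamma|$ *admissible* if it is smooth, irreducible and transversal to all the $e_i$. A general member is admissible. We also write $C$ for its images in $S$ and in $\mathbb P^3$.

The space curve $C$ has degree $14$ and geometric genus $5$. It is smooth away from $p_1,\dots,p_9$. At each of these nine points it has three smooth branches. Their tangent directions are three distinct points of a smooth conic, so they are independent.

Let $\pi\colon X=X_C\to\mathbb P^3$ be the normalized blow-up of the symbolic square $I_C^{(2)}$. Away from the nine triple points it is the blow-up of $C$. Let $H=\pi^*\mathcal O(1)$, let $E$ be the exceptional divisor, and put $A=-K_X$. For related constructions, see [BL] for smooth curves on quartics and [PR] for singular curves.

**Proposition 4.1.**

(a) *$X$ is $\mathbb Q$-factorial and terminal. Its singularities are nine points of type $\frac12(1,1,1)$. We have $A=4H-E$ and $\operatorname{Cl}(X)=\mathbb ZH\oplus\mathbb ZA$. Every irreducible curve contracted by $\pi$ is smooth and has $A$-degree at least $\frac12$.*

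(b) *The strict transform of $\bar S$ is isomorphic to $S$ and lies in $|A|$. The singular points of $X$ are the $q_i$. We have $H|_S=h$, $A|_S=\alpha$ and $E|_S=C+e_0$. The curve $e_0$ has normal bundle $\mathcal O\oplus\mathcal O(-1)$ in $X$.*

(c) *$A$ is nef and big, and $|A|=\{S\}$. The morphism $X\to Z=Z_C$ to the anticanonical model is small and is an isomorphism near $S$.*

*Proof.* Near a triple point, choose analytic coordinates in which $C$ is the union of the three axes. Then
$$I_C^{(2)}=(z_1z_2z_3,\ z_1^2z_2^2,\ z_1^2z_3^2,\ z_2^2z_3^2).$$
Its normalized blow-up is toric. The fan subdivides the octant into four simplicial cones, using the rays $(0,1,1)$, $(1,0,1)$, $(1,1,0)$.

The central chart is $\mathbb C^3_u/\pm1$, with $z=(u_2u_3,u_1u_3,u_1u_2)$. The other three charts are smooth and have the form $z=(wz_2z_3,z_2,z_3)$, up to permutation. The fibre over the origin consists of three smooth rational curves. Since $-E$ is $\pi$-ample and $2A$ is Cartier, (a) follows.

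The local equation of $\bar S$ is $a_1z_2z_3+a_2z_1z_3+a_3z_1z_2$. The $a_i$ are units, because the point is a node. In the central chart the strict transform is $\sum a_iu_i=0$. In the other charts it misses the fibre over the origin. So it meets that fibre only at the singular point of $X$. It is thus locally finite and birational over the normal surface $\bar S$, hence locally isomorphic to it.

At $p_0$ we blow up a smooth curve through a node of $\bar S$. This resolves the node, and $e_0$ is the fibre of $E$ over $p_0$. From $E\cdot e_0=-1$ we get $E|_S=C+e_0\sim4h-\alpha$. This proves (b).

Since $S|_S=\alpha$ is ample, $A$ is nef with $A^3=\frac12$, and curves of $A$-degree zero are disjoint from $S$. By (b), restriction $\operatorname{Cl}(X)\to\operatorname{Cl}(S)$ is injective. So no prime divisor is disjoint from $S$, and $X\to Z$ is small. Finally $h^0(A)=1$, because $h^0(\alpha)=0$. $\square$

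We record that $H\cdot A^2=2$ and $A^3=\frac12$.

The next proof uses the method of maximal singularities, as in [CPR]. We need two standard facts about a mobile system $\mathcal M$ on a smooth threefold. Let $F$ be an exceptional divisor with discrepancy $\le0$ for $\frac1n\mathcal M$.

* The multiplicity of $\mathcal M$ along the centre of $F$ is at least $n$.
* If the centre is a point $x$, then $\operatorname{mult}_x(M_1\cdot M_2)\ge4n^2$ for general $M_1,M_2\in\mathcal M$. This is the $4n^2$-inequality [Cor, §3], applied to $(\frac1n+\varepsilon)\mathcal M$ with $\varepsilon\to0$.

**Proposition 4.2.** *For every admissible $C$, the variety $Z_C$ is a wall model.*

*Proof.* Condition (W1) follows from Proposition 4.1. Since $X\to Z$ is small, we may check (W2) on $X$.

Let $\mathcal M\subset|nA|$ be mobile and define a generically finite map. For general members, the effective cycle $M_1\cdot M_2$ satisfies
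$$A\cdot M_1\cdot M_2=\tfrac12n^2,\qquad H\cdot M_1\cdot M_2=2n^2.\tag{4.1}$$
It has a component through a general point of $X$, and both $A$ and $H$ are positive on that component. Suppose that some exceptional divisor has discrepancy $\le0$ for $(X,\frac1n\mathcal M)$.

*Case 1: its centre contains some $q_i$* (compare [Kaw]). Let $X'\to X$ be the blow-up of $q_i$. Its exceptional divisor $P\cong\mathbb P^2$ has normal bundle $\mathcal O(-2)$ and discrepancy $\frac12$. Write $\mathcal M'\sim_{\mathbb Q}nA-mP$ for the strict transform.

If $m<n/2$, a general member of $\mathcal M'$ cuts on $P$ a curve of degree $2m<n$. So $\mathcal M'$ has multiplicity less than $n$ at every point of $P$. Then $(X,\frac1n\mathcal M)$ is terminal near $q_i$, contrary to our assumption.

Thus $m\ge n/2$, and the strict transform $S'\sim_{\mathbb Q}A-\frac12P$ of $S$ is big. But the pull-back of $S'|_{S'}$ to $R$ is $\frac12(h-e_0-e_i)$. This class has square zero. It is nef, because the planes through $p_0$ and $p_i$ cut a pencil in $|h-e_0-e_i|$ with no fixed curve. So $S'$ is nef and $S'^3=0$, which contradicts bigness.

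*Case 2: its centre is a smooth point $x$.* Every irreducible curve $\gamma\subset X$ satisfies
$$\operatorname{mult}_x\gamma\le(H+2A)\cdot\gamma.$$
If $\gamma$ is not contracted by $\pi$, use a general plane through $\pi(x)$. Otherwise use Proposition 4.1(a). By (4.1), $\operatorname{mult}_x(M_1\cdot M_2)\le3n^2$. This contradicts the $4n^2$-inequality.

*Case 3: its centre is a curve $c$ in the smooth locus.* Then $m=\operatorname{mult}_c\mathcal M\ge n$, so $M_1\cdot M_2\geq n^2c$. By (4.1) and the presence of a further component through a general point, $A\cdot c<\frac12$ and $H\cdot c<2$. Both numbers are integers, and $A$ is $\pi$-ample. Hence $A\cdot c=0$ and $H\cdot c=1$. So $\pi$ maps $c$ isomorphically onto a line $\ell$.

Blow up $c$, with exceptional divisor $\Phi$. We claim that $H+2A-\Phi$ is nef.

The planes through $\ell$ give a pencil in $|H-\Phi|$ whose base locus lies over the finite set $\ell\cap C$. So it suffices to test the fibres of $\Phi\to c$ and the strict transforms $\gamma'$ of $\pi$-contracted curves $\gamma$. The fibres have degree $1$. Since $\pi|_c$ is a closed embedding, the scheme $c\cap\gamma$ has length at most one. Hence $\Phi\cdot\gamma'\le1\le2A\cdot\gamma$. This proves the claim.

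We have $\Phi^3=2$, $H\cdot\Phi^2=-1$ and $A\cdot\Phi^2=0$. Therefore
$$(nA-m\Phi)^2\cdot(H+2A-\Phi)=3n^2-3m^2\le0.$$
On the other hand, the strict transforms of $M_1$ and $M_2$ meet in an effective cycle with a component through a general point. On that component $H-\Phi$ is non-negative and $A$ is positive. So the displayed number is positive, a contradiction. $\square$

## 5. The wall models have no symmetry

We distinguish the varieties $Z_C$ by the first infinitesimal neighbourhood of their unique anticanonical surface.

Adapting the terminology of [BE], a *ribbon* is a closed embedding $S\hookrightarrow T$ whose ideal has square zero and is isomorphic to $\mathcal O_S(-\alpha)$. Isomorphisms of ribbons are required to be the identity on $S$. Precomposing the embedding with $\sigma$ gives another ribbon $T^\sigma$.

By (3.2) and the Euler sequence, the sheaf $(\pi|_S)^*T_{\mathbb P^3}\otimes\mathcal O_S(-\alpha)$ has $H^0=H^1=0$. Hence $S\to\mathbb P^3$ extends uniquely to a morphism $T\to\mathbb P^3$. The pull-back of $\det\Lambda$ to $T$ vanishes on $S$, so it defines a section
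$$s_T\in H^0(S,4h-\alpha).$$
Up to a non-zero scalar, $s_T$ depends only on the isomorphism class of the ribbon.

For admissible $C$, let $T_C$ be the Cartier divisor $2S\subset X_C$. The extension is then $\pi|_{T_C}$, and $\pi^*\bar S=S+E$. So
$$\operatorname{div}s_{T_C}=C+e_0.\tag{5.1}$$
In particular, $T_C$ determines $C$.

**Lemma 5.1.** *There is a non-identity projective involution $C\mapsto C^\sigma$ of $|\Gamma|$ such that $(T_C)^\sigma\cong T_{C^\sigma}$ whenever $C$ and $C^\sigma$ are admissible.*

*Proof.* For a pair $l=(l_1,l_2)\in\mathbb C^6$ of linear forms in $y$, define $T_l\subset\mathbb P(1,2,2,2,3,3)$, with coordinates $x,y,u,v$, by
$$x^2=0,\qquad u^2-f+xl_1v=0,\qquad v^2-g+xl_2u=0.$$
Its homogeneous ring is flat over $\mathbb C[x]/(x^2)$. By Lemma 3.2 it is a ribbon, with ideal identified with $\mathcal O_S(-\alpha)$ by means of $x$. Rescaling $x$ gives $T_{cl}\cong T_l$ for $c\ne0$. The substitution $v\mapsto-v$ gives $T_{(l_1,l_2)}^\sigma\cong T_{(-l_1,l_2)}$.

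*Every $T_C$ is isomorphic to some $T_l$.* Let $x\in H^0(X,A)$ define $S$. By vanishing, $H^1(X,jA)=0$ for $j\ge0$. So the quotient of $\bigoplus H^0(X,jA)$ by the non-zero-divisor $x$ is the ring of Lemma 3.2. The generators and the two relations therefore lift, and $Z_C$ is a complete intersection of type $(6,6)$.

Modulo $x^2$ its equations have the form
$$u^2-f+x(au+l_1v),\qquad v^2-g+x(l_2u+bv),$$
with $a,b,l_1,l_2$ linear in $y$. Completing the squares removes $a$ and $b$.

*The map $l\mapsto s_{T_l}$ is linear and injective.* The construction of $s_{T_l}$ can be carried out over the affine base $\mathbb C^6$, since the same cohomology groups vanish there. So this map is polynomial. Rescaling $x$ shows that it is homogeneous of degree one. Hence it is linear.

By (5.1), its image contains an equation of $C+e_0$ for every admissible $C$. These equations span a space of dimension $6$. So the map is injective and identifies $\mathbb P(\mathbb C^6)$ with $|\Gamma|+e_0$.

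The required involution is the one induced by $(l_1,l_2)\mapsto(-l_1,l_2)$. $\square$

Note that $C^\sigma$ is not the image $\sigma(C)$, which lies in a different class. Call $C$ *good* if $C$ and $C^\sigma$ are admissible and distinct. Good curves form a dense open subset of $|\Gamma|$.

**Proposition 5.2.** *Let $C$ and $C_1$ be good. If $Z_C\cong Z_{C_1}$, then $C_1\in\{C,C^\sigma\}$. Moreover $\operatorname{Aut}(Z_C)$ is trivial.*

*Proof.* An isomorphism $\theta\colon Z_C\to Z_{C_1}$ preserves the unique anticanonical divisor $S$, and hence also $2S$. The automorphism $\theta|_S$ fixes $\alpha$. It preserves $\langle h,\alpha\rangle$, which is the image of the class group of the threefold.

So $\theta|_S$ sends the class $h-4\alpha$, which is orthogonal to $\alpha$, to $\pm(h-4\alpha)$. Thus it sends $h$ to $h$ or to $\sigma h$. By Lemma 3.1(c), $\theta|_S$ is the identity or $\sigma$. By (5.1) and Lemma 5.1, we get $C_1=C$ in the first case and $C_1=C^\sigma$ in the second.

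Since $C\ne C^\sigma$, an automorphism of $Z_C$ is the identity on $S$. It therefore fixes the class $H$. So it comes from a projective transformation fixing $\bar S$ pointwise, and it is the identity. $\square$

**Lemma 5.3.** *If $C$ is good, then $H^0(X,jA-H)=0$ for all $j\le7$.*

*Proof.* Suppose not. Subtracting copies of $S$, we find an effective divisor $D\sim jA-H$ with $j\le7$ that does not contain $S$. Then $\sigma(D|_S)\sim h-(8-j)\alpha$ is effective. The case $j=7$ is excluded by (3.2). For $j\le5$ this class has negative degree against $h$. So $j=6$ and $D|_S=\delta$.

It follows that $D$ is Cartier and smooth along $\delta$. Its equation gives a non-zero map
$$\mathcal O_\delta(2)=\mathcal O(-D)|_\delta\longrightarrow N^*_{\delta/X}.$$
The conormal bundle of $\delta$ in $X$ equals its conormal bundle in $2S$. By Lemma 5.1, it is therefore isomorphic to the conormal bundle of $e_0$ in $X_{C^\sigma}$. This is $\mathcal O\oplus\mathcal O(1)$, by Proposition 4.1(b). It receives no non-zero map from $\mathcal O(2)$. $\square$

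## 6. The other end of the link

Put $H'=8A-H=31H-8E$, so that $H'|_S=\sigma h$.

**Lemma 6.1.** *If $C$ is good, then $|H'|$ is non-empty and mobile, and at most two of the $q_i$ are base points.*

*Proof.* We use the restriction sequences
$$0\to\mathcal O_X((j-1)A-H)\to\mathcal O_X(jA-H)\to\mathcal O_S(j\alpha-h)\to0.$$
They are exact at $q_i$, being the invariant parts of the corresponding sequences on the smooth double cover.

We have $(j\alpha-h)^2=\frac12j^2-4j+4$. By (3.1), the values of $\chi(S,j\alpha-h)$ for $j=1,\dots,8$ are
$$0,\ 1,\ -2,\ 0,\ -2,\ 1,\ 0,\ 4.$$
Since $\chi(X,-H)=\chi(\mathbb P^3,\mathcal O(-1))=0$, we obtain $\chi(X,H')=2$.

For $j\ge9$ the class $j\alpha-h=\sigma h+(j-8)\alpha$ is ample, so its $H^1$ vanishes. Hence $H^2(X,H')$ injects into $H^2(X,jA-H)$ for all $j\ge8$. For large even $j$ the latter group is zero, by Serre vanishing on $Z$ and the Leray spectral sequence, because the fibres of $X\to Z$ have dimension at most one. Thus $h^0(X,H')\ge2$.

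By Lemma 5.3, restriction $H^0(X,H')\to H^0(S,\sigma h)$ is injective. After applying $\sigma$, its image is a linear system of planes of dimension at least one. By Lemma 3.1(a), such a system has at most two nodes as base points, and its fixed part on $S$ is $0$ or $e_0$.

A fixed component $D$ of $|H'|$ would therefore satisfy $D|_S=\delta$. Then $D\sim6A-H$, contrary to Lemma 5.3. $\square$

**Lemma 6.2.** *For general $(\Lambda,p_0)$ and general $C\in|\Gamma|$, no $q_i$ is a base point of $|H'|$.*

*Proof.* The ten nodes form a general linear section of the irreducible variety of symmetric matrices of rank at most two. By the uniform position theorem [ACGH, III.1], their monodromy group is the full symmetric group. So the space $\mathcal P$ of triples consisting of a general $\Lambda$, an ordering of the nodes and an admissible $C$ is irreducible.

Let $\mathcal P_i\subset\mathcal P$ be the locus where $q_i$ is a base point. The blow-up of $q_i$ gives the toric valuation $(1,1,1)$, along which $E$ has order $\frac32$. So $\mathcal P_i$ is defined by the following condition: every form of degree $31$ with multiplicity at least $8$ along $C$ has multiplicity greater than $12$ at $p_i$. This condition is constructible.

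Renumbering $p_1,\dots,p_9$ permutes the sets $\mathcal P_i$ transitively. If one of them were dense, all would be. Their intersection would then contain a dense open set, and hence a triple with $C$ good. This contradicts Lemma 6.1. $\square$

Let $X^+\to Z$ be the flop of $X\to Z$. If $X\to Z$ is an isomorphism, put $X^+=X$. Terminal threefold flops exist and preserve analytic singularity types [KM, Theorems 6.14 and 6.15]. Thus $X^+$ is projective and $\mathbb Q$-factorial of Picard rank two. It agrees with $X$ near $S$ and is smooth away from the $q_i$. The class $H'$ is Cartier on $X^+$.

**Proposition 6.3.** *Suppose $C$ is good and no $q_i$ is a base point of $|H'|$. Then $|H'|$ defines a birational morphism $X^+\to\mathbb P^3$.*

*Proof.* We use Mori's deformation estimate: a rational curve of positive anticanonical degree in the smooth locus of a threefold moves in a family of dimension at least one [Kol, II.1].

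*Step 1: $H'$ is nef on $X^+$.* One extremal ray of $X^+$ is spanned by the flopped curves, or by the fibres of $\pi$ if there is no flop. The class $H'=8A-H$ is positive on it.

The other ray is $K$-negative, so it is spanned by a rational curve. If $H'$ were negative on this curve, then the curve and all its deformations would lie in the base locus of $|H'|$. The curve would then avoid the $q_i$, so its deformations would sweep out a surface. This contradicts Lemma 6.1.

Since $H'\cdot\delta=h\cdot e_0=0$, the second ray is spanned by $\delta$. Let $\varphi\colon X^+\to Y$ be its contraction. Then $H'=\varphi^*H_Y$ for an ample Cartier divisor $H_Y$.

*Step 2: $\varphi$ is divisorial.* We have $H'^2\cdot S=4$, so $\dim Y\ge2$. If $\dim Y=2$, the anticanonical surface $S$ has degree two over $Y$. The covering involution is then a non-trivial automorphism of $R$ fixing $\sigma h$. Conjugating it by $\sigma$ contradicts Lemma 3.1(c).

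So $\varphi$ is birational. The curve $\delta$ lies in the smooth locus and $A\cdot\delta=1$, so $\delta$ moves. Hence $\varphi$ contracts a prime divisor $E'$, with $E'\cdot\delta<0$.

*Step 3: $E'\sim4H'-A$.* As $H'$ is nef and big, $H^1(X^+,H'-S)=0$. Together with Lemma 5.3 this gives $H^0(X^+,H')\cong H^0(S,\sigma h)$. So $|H'|$ defines a map $\psi$ to $\mathbb P^3$ that is regular near $S$. In suitable coordinates, $\psi|_S=\pi|_S\circ\sigma$.

Thus $\psi|_{2S}$ is the unique extension attached to the ribbon $(T_C)^\sigma\cong T_{C^\sigma}$. By (5.1), the section $\psi^*\det\Lambda$ of $4H'$ has divisor $S+D'$, where
$$D'\sim4H'-A,\qquad D'|_S=\sigma(C^\sigma)+\delta.$$

Since $D'\cdot\delta=-1$, the divisor $D'$ contains $E'$. So $E'|_S$ is an effective subdivisor of $\sigma(C^\sigma)+\delta$ that is negative on $\delta$. The curve $\sigma(C^\sigma)$ is irreducible, so $E'|_S$ is either $\delta$ or $D'|_S$.

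Restriction of divisor classes to $S$ is injective. The first possibility gives $E'\sim6A-H$, which Lemma 5.3 excludes. Hence $E'\sim4H'-A$.

*Step 4.* Pushing forward gives $-K_Y\sim4H_Y$. A terminal Fano threefold whose anticanonical class is four times an ample Cartier divisor is $\mathbb P^3$, and that divisor is a plane. This is the Kobayashi–Ochiai theorem in the form [IP, Theorem 3.1.14]. $\square$

We obtain a Cremona transformation $\chi_C$, given by
$$\mathbb P^3\longleftarrow X_C\longrightarrow Z_C\longleftarrow X_C^+\longrightarrow\mathbb P^3.$$
It is defined by the forms of degree $31$ with multiplicity at least $8$ along $C$. This system is mobile, so $\chi_C$ has degree $31$. In particular $\chi_C\notin\operatorname{PGL}_4$.

## 7. Proof of Theorem A

Apply the preceding sections over an algebraic closure $\bar k$ of $k$.

The $k$-points are Zariski dense in the variety of pairs $(\Lambda,p_0)$. Indeed, one chooses the point $p_0$, chooses the quadratic form $\Lambda(p_0)$ as a product of two linear forms, and chooses the remaining coefficients of $\Lambda$ freely. So we may fix a pair over $k$ for which Lemmas 3.1 and 6.2 hold.

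The surface $R$, the divisor $e$, and the line bundles $h$ and $\eta$ are then defined over $k$. Hence $|\Gamma|\cong\mathbb P^5_k$. The curves satisfying the hypotheses of Proposition 6.3 contain a dense open subset of $\mathbb P^5_{\bar k}$. This subset has $|k|$ points with coordinates in $k$. Among them choose a set $I$ of cardinality $|k|$ containing at most one curve from each pair $\{C,C^\sigma\}$.

For $C\in I$, the space of forms defining $\chi_C$ is defined over $k$. Choosing a basis over $k$, we get $\chi_C\in\operatorname{Bir}(\mathbb P^3_k)$, of degree $31$.

By Propositions 4.2 and 5.2, the varieties $Z_C$, $C\in I$, are pairwise non-isomorphic wall models with trivial automorphism groups. Proposition 2.4, applied to
$$\mathbb G=\operatorname{Bir}(\mathbb P^3_k)\subset\operatorname{Bir}(\mathbb P^3_{\bar k})$$
and to the non-linear maps $\chi_C$, proves the theorem. $\blacksquare$

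## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, *J. Amer. Math. Soc.* 23 (2010).

[BE] D. Bayer, D. Eisenbud, Ribbons and their canonical embeddings, *Trans. Amer. Math. Soc.* 347 (1995).

[BL] J. Blanc, S. Lamy, Weak Fano threefolds obtained by blowing-up a space curve and construction of Sarkisov links, *Proc. London Math. Soc.* 105 (2012).

[BLZ] J. Blanc, S. Lamy, S. Zimmermann, Quotients of higher-dimensional Cremona groups, *Acta Math.* 226 (2021).

[BSY] J. Blanc, J. Schneider, E. Yasinsky, Birational maps of Severi–Brauer surfaces, with applications to Cremona groups of higher rank, arXiv:2211.17123.

[BY] J. Blanc, E. Yasinsky, Quotients of groups of birational transformations of cubic del Pezzo fibrations, *J. Éc. polytech. Math.* 7 (2020).

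[Cor] A. Corti, Singularities of linear systems and 3-fold birational geometry, in *Explicit Birational Geometry of 3-folds*, Cambridge Univ. Press, 2000.

[Cos] F. Cossec, Reye congruences, *Trans. Amer. Math. Soc.* 280 (1983).

[CPR] A. Corti, A. Pukhlikov, M. Reid, Fano 3-fold hypersurfaces, in *Explicit Birational Geometry of 3-folds*, Cambridge Univ. Press, 2000.

[Dés] J. Déserti, Cremona maps and involutions, arXiv:1708.01569.

[Huy] D. Huybrechts, *Lectures on K3 Surfaces*, Cambridge Univ. Press, 2016.

[IP] V. Iskovskikh, Yu. Prokhorov, *Fano Varieties*, Encyclopaedia Math. Sci. 47, Springer, 1999.

[Kal] A.-S. Kaloghiros, Relations in the Sarkisov program, *Compos. Math.* 149 (2013).

[Kaw] Y. Kawamata, Divisorial contractions to 3-dimensional terminal quotient singularities, in *Higher-Dimensional Complex Varieties*, de Gruyter, 1996.

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.

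[Kol] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[LaS] S. Lamy, J. Schneider, Generating the plane Cremona groups by involutions, *Algebr. Geom.* 11 (2024).

[LiS] H.-Y. Lin, E. Shinder, Motivic invariants of birational maps, *Ann. of Math.* 199 (2024).

[LZ] S. Lamy, S. Zimmermann, Signature morphisms from the Cremona group over a non-closed field, *J. Eur. Math. Soc.* 22 (2020).

[Nik] V. Nikulin, On Kummer surfaces, *Math. USSR Izv.* 9 (1975).

[PR] Yu. Prokhorov, M. Reid, On $\mathbb Q$-Fano 3-folds of Fano index 2, *Adv. Stud. Pure Math.* 70 (2016).

[SC] V. V. Shokurov, S. R. Choi, Geography of log models: theory and applications, *Cent. Eur. J. Math.* 9 (2011); arXiv:0909.0288.

[SD] B. Saint-Donat, Projective models of K-3 surfaces, *Amer. J. Math.* 96 (1974).

[Ser] J.-P. Serre, *Trees*, Springer, 1980.

[Zik] S. Zikas, Rigid birational involutions of $\mathbb P^3$ and cubic threefolds, *J. Éc. polytech. Math.* 10 (2023).
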